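\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\sn}{\mathsf n}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\La}{\Lambda}
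\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{A De Giorgi--Nash theorem for lattice gases on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a conservative lattice gas on $\Z^d$ whose local moves preserve the Bernoulli measures reaches local equilibrium at a polynomial rate. The estimate holds in every dimension, at every site and time, and uniformly in the initial configuration. The rates need not be translation invariant, reversible, attractive, or of gradient type. We deduce the attractor property, a H\"older estimate for local statistics, and convergence to equilibrium from every configuration with an asymptotic density in $(0,1)$. The proof adapts the whole-space relative entropy method of Fehrman and Gess.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes the long-time behavior, from arbitrary initial data, of lattice gases $(\eta_t)$ on $\{0,1\}^{\Z^d}$ with generators of the type
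\begin{equation}\label{gen}
\cL f(\eta)=\sum_{z\in\Z^d}\ \sum_{\xi\in\{0,1\}^{V_z}}c_z(\eta|_{V_z},\xi)\big(f(\eta^{z,\xi})-f(\eta)\big).
\end{equation}
Here $V_z$ is a cube of fixed size about $z$, and $\eta^{z,\xi}$ is obtained by replacing $\eta$ on $V_z$ by a configuration $\xi$ with the same number of particles. The rates are bounded and nondegenerate, and each local generator preserves the Bernoulli measures $\nu_\gamma$, $\gamma\in[0,1]$; see Assumption~\ref{a_rates}. The model examples are exclusion processes with speed change, whose rates may vary arbitrarily in space, and asymmetric exclusion processes with finite range, mean zero jumps.

The problem is to show that the law of $\eta_t$ approaches the set of mixtures of the $\nu_\gamma$. This is called the attractor property. It does not follow from a description of the invariant measures, since in dimension two and higher no general theorem makes limit points invariant. For symmetric simple exclusion it follows from duality. Without duality there are two difficulties. First, entropy flows in from infinity. The classical estimate allows a dissipation of order $r^{d-2}$ per unit time in a box of side $r$, which does not exclude persistent nonequilibrium behavior when $d\geq3$. Second, entropy methods control averages over space and time, and the question concerns one place at one time.

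Our starting point is the treatment of conservative stochastic PDEs with nonintegrable data by Fehrman and Gess \cite{FG26}. They control the errors of a spatial cutoff by the dissipation of relative entropy, through Sobolev inequalities. Their entropy estimate survives the addition of a control, at the price of its cost, and it tolerates the singularities of $\sqrt\rho$ and $\log\rho$ at vacuum. We use this mechanism twice, in Proposition~\ref{prop_entropy} for the particle system and in Proposition~\ref{prop_skel} for a skeleton equation. We do not use their kinetic formulation.

The control arises because we condition the process on its coarse-grained trajectory, future included, which costs very little entropy. We show that the conditioned density then solves
\begin{equation}\label{i_skel}
\partial_t\rho=\nabla\cdot(A\nabla\rho)-\nabla\cdot\big(\sqrt{\rho(1-\rho)}\,F\big),
\end{equation}
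with $F$ small in $L^2$ and with a uniformly elliptic, measurable matrix $A$. The ellipticity comes from the entropy inequality alone, so that no diffusion coefficient has to be identified. The De Giorgi--Nash theorem for \eqref{i_skel} then makes the dissipation decay from each scale to the next.

To state the results, let $\La_n=(-n,n)^d\cap\Z^d$, let $\|\cdot\|_\La$ be the total variation norm of the marginal on $\La$, and let $\bar\mu_t$ be the law of $\eta_t$. For an integer $\ell\geq1$, define the block density
\begin{equation}\label{block}
m_\ell(t,u)=\sum_x\omega_\ell(x-u)\eta_t(x),\qquad \omega_\ell(x)=Z_\ell^{-1}\psi(x/\ell),\qquad\psi(y)=\prod_{i=1}^d(1-y_i^2)_+^{2d},
\end{equation}
where $Z_\ell$ normalizes $\omega_\ell$ to a probability.

\begin{thm}[cf.\ Theorem~\ref{thm_decay}, Propositions~\ref{prop_blocks} and \ref{prop_fixed}]\label{thm_main}
Let Assumption~\ref{a_rates} hold. There exist $\beta\in(0,1)$ and $C<\infty$, depending only on $d$ and on the constants in the assumption, such that for every initial law, all integers $n\geq 1$ and $1\leq\ell\leq\sqrt t$, and all $|x-y|\leq\ell$ and $|t-s|\leq\ell^2$,
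\[
\big\|\bar\mu_t-\E\,\nu_{m_\ell(s,y)}\big\|_{x+\La_n}\leq Cn^{2d}\Big(\ell^{-\beta}+\big(\ell/\sqrt t\big)^\beta\Big).
\]
\end{thm}

\begin{cor}\label{cor_main}
Let Assumption~\ref{a_rates} hold. For every initial law, every $x\in\Z^d$ and $t\geq1$, there is a mixture $\nu$ of Bernoulli measures with $\|\bar\mu_t-\nu\|_{x+\La_n}\leq Cn^{2d}t^{-\beta/4}$ for all $n$. In particular, every weak limit point of $\bar\mu_t$ is such a mixture. Furthermore, if $|f|\leq1$ depends only on $\La_n$ and $s\geq t\geq1$, then
\[
\big|\E f(\eta_t(x+\cdot))-\E f(\eta_s(y+\cdot))\big|\leq Cn^{2d}\Big(\frac{1+|x-y|+|t-s|^{1/2}}{\sqrt t}\Big)^{\beta/2}.
\]
\end{cor}

The last estimate is the analogue of Nash's continuity theorem. The second main result identifies the limit.

\begin{thm}[cf.\ Section~\ref{sec_conv}]\label{thm_conv}
Let Assumption~\ref{a_rates} hold and let $\gamma\in(0,1)$. If the initial configuration $\eta$ satisfies $L^{-d}\sum_x\phi(x/L)\eta(x)\to\gamma\int\phi$ as $L\to\infty$ for every $\phi\in C_c(\R^d)$, then $\bar\mu_t\to\nu_\gamma$ weakly as $t\to\infty$.
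\end{thm}

The exponent $\beta$ is not explicit. We do not treat a nonzero drift, jumps of infinite range, or interacting Gibbs measures.

\subsection{Comments on the literature}
The ergodic theory of symmetric exclusion is due to Liggett and Spitzer; see \cite[Chapter~VIII]{Lig}. Bramson and Liggett \cite{BL} discuss how little is known without symmetry when $d\geq2$. In one dimension, Mountford \cite{Mou} and Ram\'irez and Varadhan \cite{RV} proved that limit points are invariant. The finite-volume entropy method of Holley and Stroock \cite{HS}, which Jahnel and K\"oppl \cite{JK} extended to periodic orbits, is confined to $d\leq2$. Marcovici and Taati \cite{MT} recently proved rapid convergence for systems with positive rates and a stationary Bernoulli measure; positivity of the rates excludes a conservation law. We know of no earlier proof of the attractor property for speed change or asymmetric mean zero exclusion in $d\geq3$, even without a rate.

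Pointwise local equilibrium is classical for attractive systems started from local equilibrium; see Landim \cite{Lan} and Kipnis and Landim \cite[Chapter~9]{KL}. Kosygina \cite{Kos} proved a version at the level of the specific entropy. Relaxation in $L^2(\nu_\gamma)$ was studied by Cancrini, Cesi, and Roberto \cite{CCR}. Quantitative homogenization of translation invariant nongradient systems was developed by Giunti, Gu, and Mourrat \cite{GGM} and Funaki, Gu, and Wang \cite{FGW}. Skeleton equations with square root coefficients were analyzed in \cite{FG23,FGH}.

Several of our tools have well-known sources. Infinite-volume entropy estimates go back to Fritz \cite{Fri}, and the use of entropy increments at the boundary is as in Landim and Mourragui \cite{LM}. Section~\ref{sec_blocks} is a quantitative form of the block estimates of Guo, Papanicolaou, and Varadhan \cite{GPV}. The cost of a flux is that of \cite{BFG}, and the use of cycles for mean zero processes is due to Varadhan \cite{Var}. The iteration over scales follows Avellaneda and Lin \cite{AL}, and the choice of a scale by monotonicity resembles Armstrong and Smart \cite{AS}. The last step uses Stein's proof of analyticity \cite{Ste} and the sampling argument of Diaconis and Freedman \cite{DF}.

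\subsection{Overview}
Section~\ref{sec_entropy} proves the relative entropy estimate for the conditioned process. Section~\ref{sec_skel} is deterministic and treats \eqref{i_skel}. Section~\ref{sec_decay} combines the two and proves the decay of the dissipation. Section~\ref{sec_le} removes the time average and proves the results stated above.

\section{The relative entropy estimate}\label{sec_entropy}

\subsection{The setting}
Distances are measured in the maximum norm, and gradients and currents in the Euclidean norm. For real $r>0$ let $B_r=(-r,r)^d$, $\La_r=B_r\cap\Z^d$, and $Q_r=(-r^2,r^2)\times B_r$. Let $\sn$ be the product of Lebesgue and counting measure on $\R\times\Z^d$. Fix an integer $R\geq1$ and let $V_z=z+\{-R,\dots,R\}^d$. We write $\xi^{x,y}$ for $\xi$ with the values at $x$ and $y$ exchanged.

\begin{assumption}\label{a_rates}
There is $c_*\in(0,1]$ such that the following hold for every $z\in\Z^d$.
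\begin{enumerate}[(i)]
\item \emph{Conservation}: $0\leq c_z\leq c_*^{-1}$, and $c_z(\xi,\xi')=0$ unless $\xi\neq\xi'$ have the same number of particles.
\item \emph{Local balance}: $\sum_{\xi'}c_z(\xi,\xi')=\sum_{\xi'}c_z(\xi',\xi)$ for every $\xi$.
\item \emph{Nondegeneracy}: for all $\xi$ and $i$, the configurations $\xi$ and $\xi^{z,z+e_i}$ are connected in the graph whose edges are the pairs with $c_z(\xi',\xi'')+c_z(\xi'',\xi')\geq c_*$.
\end{enumerate}
\end{assumption}

Constants $c,C\in(0,\infty)$ depend only on $d$, $R$, and $c_*$ unless indicated. The process is constructed from independent Poisson clocks of rates $c_z(\xi,\xi')$.

\begin{remark}
The assumption clearly holds if each bond is exchanged at a finite range rate that is bounded above and below and is unchanged by the exchange.

It also holds for exclusion with a finitely supported, mean zero jump law $p$ whose support generates $\Z^d$. Indeed, the nonnegative weights with mean zero on this support form a rational cone. Hence $p$ is a positive combination of integer weights with mean zero, each of which counts the steps of a closed path. This gives a finitely supported flow $g\geq0$ with $\sum_yg(x,y)=\sum_yg(y,x)$ and $\sum_zg(x-z,y-z)=p(y-x)$. After averaging $g$ over translations by a large cube, its support connects $0$ to each $e_i$. Let $c_z$ move a particle from $x$ to an empty site $y$ at rate $g(x-z,y-z)$, with $R$ large. Then (i) and (iii) hold, and (ii) is the identity $\sum g(x,y)(\xi(x)-\xi(y))=0$.
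\end{remark}

Let $\Psi(a|b)=a\log(a/b)-a+b$. We will use that
\begin{equation}\label{psi}
(\sqrt a-\sqrt b)^2\leq\Psi(a|b)\leq C\big(1+\log_+\tfrac ab\big)(\sqrt a-\sqrt b)^2,\qquad a\varphi\leq\Psi(a|b)+b(e^\varphi-1).
\end{equation}
The Hellinger metric on $[0,1]$ is given by $h^2(a,b)=(\sqrt a-\sqrt b)^2+(\sqrt{1-a}-\sqrt{1-b})^2$. Its square is jointly convex, and $\frac14|a-b|^2\leq h^2(a,b)\leq2|a-b|$.

For a probability $\mu$ and a finite set $\La$, we write $\mu(\xi)$ for the marginal on $\{0,1\}^\La$ and define
\[
I^\La_{x,y}=\sum_\xi\big(\sqrt{\mu(\xi^{x,y})}-\sqrt{\mu(\xi)}\big)^2,\qquad D_\La=\sum_{b\subset\La}I^\La_b,\qquad J^\La_z=\sum_{b\subset V_z}I^\La_b,
\]
where $b$ denotes a nearest neighbor bond. These are convex in $\mu$ and nondecreasing in $\La$, and $I^\La_{x,y}\leq2$. The Hellinger distance is invariant under permutations of sites. Writing a transposition as a product of adjacent ones, we obtain for a box $\La$ that
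\begin{equation}\label{path}
I^\La_{x,y}\leq C|x-y|D_\La\quad\text{and}\quad\sum_{x:\,x,x+v\in\La}I^\La_{x,x+v}\leq C|v|^2D_\La.
\end{equation}
In the second bound only the bonds on the paths used are needed, so that it localizes.

If $V_z\subset\La$, a \emph{$z$-class} is a maximal set $S\subset\{0,1\}^\La$ of configurations that agree off $V_z$ and have the same number of particles. We regard $c_z$ as a function of pairs in a class, and write $\osc_zf(\xi)$ for the oscillation of $f$ on the class of $\xi$. Classes have bounded size. Therefore, using (iii) for the second inequality,
\begin{equation}\label{class}
\sum_S(\osc_S\sqrt\mu)^2\leq CJ_z^\La,\qquad \sum_iI^\La_{z,z+e_i}\leq C\sum_{\xi,\xi'}c_z(\xi,\xi')\big(\sqrt{\mu(\xi')}-\sqrt{\mu(\xi)}\big)^2.
\end{equation}

\subsection{The conditioned process}
The assumption is preserved by translations. We move a given point $(t_*,x_*)$ to the origin, so that the process starts at time $-t_*$.

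An \emph{observation} is any random variable $Y$ with finitely many values. For a value $y$ of positive probability, let
\[
\Q=\P(\,\cdot\,|Y=y),\qquad K=-\log\P(Y=y),
\]
let $\mu_t$ be the law of $\eta_t$ under $\Q$, and let $\rho_t(x)=\mu_t(\eta(x))$. From now on $I$, $D$, and $J$ refer to $\mu_t$. All these objects are functions of $Y$, and $\E$ averages over $Y$. For $r\leq\sqrt{t_*}$ we define
\[
\cD(r)=\int_{-r^2}^{r^2}D_{\La_r}(\mu_t)\,dt,\qquad\cD^*(r)=\sup_Y\E\cD(r),
\]
where the supremum is over observations with at most $\exp(r^{1/10})$ values. We call these \emph{admissible at scale $r$}; they satisfy $\E K\leq r^{1/10}$. By convexity, $\E\cD(r)$ increases when $Y$ is refined.

Fix an ambient box $\La_r$. For $V_z\subset\La_r$ and $\xi,\xi'\in\{0,1\}^{\La_r}$, let $N_t^{z,\xi,\xi'}$ count the transitions from $\xi$ to $\xi'$ made by the clocks of $V_z$. Since $\Q\leq e^K\P$, its $\Q$-mean is Lipschitz in $t$. We call the derivative $q_z(\xi,\xi')$, and we set
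\[
k_z=\sum_{\xi,\xi'}\Psi\big(q_z(\xi,\xi')\,\big|\,c_z(\xi,\xi')\mu_t(\xi)\big),\qquad q_z[f]=\sum_{\xi,\xi'}q_z(\xi,\xi')\big(f(\xi')-f(\xi)\big).
\]
If every $V_z$ that meets the sites on which $f$ depends lies in $\La_r$, then $\frac d{dt}\mu_t(f)=\sum_zq_z[f]$. In particular $\partial_t\rho(x)=\sum_z\dot\rho_z(x)$, where $\dot\rho_z(x)=q_z[\eta(x)]$ vanishes off $V_z$ and sums to zero.

For bounded deterministic $\varphi$ with compact support in time, let
\[
M=\sum_{z,\xi,\xi'}\Big(\int\varphi\,dN-\int c_z\mathbf 1_{\{\eta_t=\xi\}}(e^\varphi-1)\,dt\Big).
\]
Then $\E e^M=1$, so Jensen's inequality gives $\Q(M)\leq K$. Optimizing over $\varphi$,
\begin{equation}\label{cost}
\int\sum_zk_z\,dt\leq K.
\end{equation}
We also write $q_z$ for the marginal flux on any $\La$ with $V_z\subset\La\subset\La_r$. By convexity its cost is at most $k_z$. If $Y$ depends only on the past of a time $s$, then $q_z=c_z\mu_t$ and $k_z=0$ for $t>s$.

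For a $z$-class $S$ let $k_S$ be its contribution to the cost, and let $a_S=(\osc_S\sqrt{\mu_t})^2+k_S$ and $\hat\mu_S=\max_S\mu_t$. The first inequality of \eqref{psi} shows that, on $S$,
\begin{equation}\label{qc}
|q_z-c_z\hat\mu_S|\leq k_S+C(\hat\mu_Sa_S)^{1/2}.
\end{equation}
By local balance, $\sum_{\xi,\xi'\in S}c_z(\xi,\xi')(f(\xi')-f(\xi))=0$. With \eqref{class} and the Cauchy--Schwarz inequality, we obtain for every $f$ on $\{0,1\}^\La$ that
\begin{equation}\label{flux}
|q_z[f]|\leq C(J_z^\La+k_z)^{1/2}\mu_t\big((\osc_zf)^2\big)^{1/2}+Ck_z\|\osc_zf\|_\infty.
\end{equation}

\subsection{The estimate with a spatial cutoff}
Let $H_\La(\mu|\nu)$ be the relative entropy of the marginals on $\La$. Let $\partial\La$ be the set of $z$ such that $V_z$ meets both $\La$ and its complement. For a profile $\gamma$, let $\nu_\gamma$ be the product measure with densities $\gamma(x)$.

\begin{prop}\label{prop_entropy}
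Let $\La\subset\La'\subset\La_r$, where $\La'$ contains every $V_z$ that meets $\La$. Let $\ve\in(0,\frac12]$, let $\gamma_t(x)\in[\ve,1-\ve]$ be Lipschitz in $t$, and let $\lambda=\log\frac\gamma{1-\gamma}$. Set
\[
a_z=J_z^{\La'}+k_z,\qquad\delta_z^2=H_{\La\cup V_z}(\mu_t|\nu_{\gamma_t})-H_\La(\mu_t|\nu_{\gamma_t}).
\]
Then, for $t_1<t_2$,
\begin{align*}
H_\La(\mu_t|\nu_{\gamma_t})\Big|_{t_1}^{t_2}&+\int_{t_1}^{t_2}\Big(cD_\La+\sum_{V_z\cap\La\neq\emptyset}\sum_{x\in V_z}\lambda(x)\dot\rho_z(x)+\sum_{x\in\La}\partial_t\lambda(x)\,(\rho-\gamma)(x)\Big)\\
&\leq\int_{t_1}^{t_2}\Big(2\sum_{V_z\subset\La}k_z+C\log\tfrac1\ve\sum_{z\in\partial\La}\big(\sqrt{a_z}\,\delta_z+a_z\big)\Big).
\end{align*}
\end{prop}

\begin{proof}
Let $\mu_\La$ be the marginal of $\mu_t$ on $\La$, so that
\[
H_\La=\sum_\xi\mu_\La\log\mu_\La-\sum_{x\in\La}\big(\lambda\rho-\log(1+e^\lambda)\big).
\]
For $\delta>0$ the derivative of $\sum(\mu_\La+\delta)\log(\mu_\La+\delta)$ is $\sum_zq_z[\log(\mu_\La+\delta)]$. By \eqref{psi}, each summand of $q_z[\cdot]$ is at most $k_z+C$, uniformly in $\delta$. Fatou's lemma then gives, in integrated form,
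\[
\frac d{dt}H_\La\leq\sum_{V_z\cap\La\neq\emptyset}\Big(q_z[\log\mu_\La]-\sum_{x\in V_z\cap\La}\lambda\dot\rho_z\Big)-\sum_{x\in\La}\partial_t\lambda\,(\rho-\gamma).
\]

\textbf{The interior terms.} If $V_z\subset\La$, we apply \eqref{psi} with $\varphi=\frac12\log(\mu_\La(\xi')/\mu_\La(\xi))$. Using local balance,
\[
q_z[\log\mu_\La]\leq2k_z-\sum c_z(\xi,\xi')\big(\sqrt{\mu_\La(\xi')}-\sqrt{\mu_\La(\xi)}\big)^2.
\]
By \eqref{class}, the last sums add up to at least $cD_\La-C\sum_{\partial\La}a_z$.

\textbf{The cutoff terms.} Let $z\in\partial\La$. On $\La\cup V_z$, let $\mu$ be the marginal of $\mu_t$ and let $\tilde\mu=\mu_\La\otimes\nu_\gamma$. Then
\[
q_z[\log\mu_\La]=q_z[\log\tilde\mu]-\sum_{x\in V_z\setminus\La}\lambda\dot\rho_z.
\]
We have $\mu\leq M\tilde\mu$ for $M=\ve^{-|V_z|}$, and $\sum(\sqrt\mu-\sqrt{\tilde\mu})^2\leq\delta_z^2$. For a class $S$ let $\delta_S=\max_S|\sqrt\mu-\sqrt{\tilde\mu}|$. By the Cauchy--Schwarz inequality, it remains to show that the contribution $T_S$ of $S$ to $q_z[\log\tilde\mu]$ satisfies
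\[
T_S\leq C\log M\,(\sqrt{a_S}\,\delta_S+a_S).
\]
If $\hat\mu_S=0$, then $q_z=0$ on $S$. Otherwise we may assume by homogeneity that $\hat\mu_S=1$.

If $a_S\leq\frac14$, then $\tilde\mu\geq1/(4M)$ on $S$. Hence $|\log\tilde\mu|\leq C\log M\,|\sqrt{\tilde\mu}-1|\leq C\log M\,(\delta_S+\sqrt{a_S})$. By local balance we may replace $q_z$ by $q_z-c_z$ in $T_S$, and \eqref{qc} gives the claim.

If $a_S>\frac14$, then $q_z\leq Ca_S$ by \eqref{qc}, and by \eqref{psi},
\[
q_z\log\frac{\tilde\mu(\xi')}{\tilde\mu(\xi)}\leq q_z\log M+q_z\log\frac{\tilde\mu(\xi')}{\mu(\xi)}\leq Ca_S\log M+2k_S+2c_z\sqrt{\mu(\xi)\tilde\mu(\xi')}.
\]
The last term is at most $C(1+\delta_S)$, which completes the proof.
\end{proof}

\begin{prop}\label{prop_apriori}
For $1\leq r\leq\sqrt{t_*}/2$ we have $\cD^*(r)\leq Cr^d$.
\end{prop}

\begin{proof}
Let $r\leq\varrho<\varrho'\leq2r$ with $\varrho'-\varrho\geq10R$. We apply Proposition~\ref{prop_entropy} on $(-\varrho^2,\varrho^2)$ with $\gamma=\frac12$, $\La'=\La_{\varrho'}$, and $\La=\La_n$, and we average over the integers $n\in[\varrho,\varrho'-2R]$. Each $z$ lies in boundedly many $\partial\La_n$, and $\delta_z$ and $J_z$ are bounded. Therefore
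\[
\cD(\varrho)\leq C(r^d+K)+\frac{C\big(r^{d+2}(\cD(\varrho')+K)\big)^{1/2}}{\varrho'-\varrho}\leq\frac12\cD(\varrho')+\frac{Cr^{d+2}}{(\varrho'-\varrho)^2}+CK.
\]
The final bound is trivial if $\varrho'-\varrho<10R$. The usual iteration \cite[Chapter~V, Lemma~3.1]{Gia} gives $\cD(r)\leq C(r^d+K)$.
\end{proof}

\subsection{Block densities}\label{sec_blocks}
We now bound the entropy and the $\delta_z$ by the dissipation. Throughout, $\ell\geq2R$ is an integer, all sites lie in $\La_r$, and $I$ and $J$ are computed on $\La_r$. For $\gamma\in[0,1]$ let
\[
\cR_t(x,\gamma)=\sup_A\ \mu_t\Big(h^2\big(\mu_t(\eta(x)\,|\,\eta|_A),\gamma\big)\Big),
\]
where $A\subset\La_r\setminus\{x\}$ ranges over the sets contained in some half-space $\{y:\pm(y_i-x_i)\leq2R\}$. If $\La$ is a box and $\gamma(\cdot)\in[\ve,1-\ve]$, then \eqref{psi} and the chain rule for entropy, in lexicographic order, give
\begin{equation}\label{chain}
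H_\La(\mu_t|\nu_\gamma)\leq C\log\tfrac1\ve\sum_{x\in\La}\cR_t(x,\gamma(x)),\qquad\delta_z^2\leq C\log\tfrac1\ve\sum_{x\in V_z}\cR_t(x,\gamma(x)).
\end{equation}

For $x,x'\notin A$, the squared Hellinger distance between the laws of $(\eta|_A,\eta(x))$ and $(\eta|_A,\eta(x'))$ is at most $I_{x,x'}$. We average over $x'$ with weights $\omega_\ell(x'-u)$ and use convexity. If $x\notin A$, $A\cap(u+\La_\ell)=\emptyset$, and $|u-x|\leq7\ell$, this gives
\begin{equation}\label{move}
\mu_t\Big(h^2\big(\mu_t(\eta(x)\,|\,\eta|_A),\gamma\big)\Big)\leq C\ell^{-d}\sum_{|v|\leq8\ell}I_{x,x+v}+2\,\Q\big(h^2(m_\ell(t,u),\gamma)\big).
\end{equation}
For each $A$ in the definition of $\cR_t(x,\gamma)$, every translate of $\ell\Z^d$ contains such a point $u$ with $|u-x|\leq3\ell$.

\begin{lem}\label{lem_time}
If $m_\ell(s,u)$ is a function of $Y$, then for $t\geq s$,
\[
\E h^2\big(m_\ell(t,u),m_\ell(s,u)\big)\leq C\ell^{-d}\Big(1+\frac{t-s}{\ell^2}\,\E\int_s^t\sum_{|z-u|\leq2\ell}J_z\Big).
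\]
\end{lem}

\begin{proof}
By the convexity of $J_z$ we may take $Y=m_\ell(s,u)$, so that $k_z=0$ after time $s$. Let $m(\eta)=\sum\omega_\ell(x-u)\eta(x)$ and $G=(\ell^{-d}+m)^{1/2}$. Since $\psi^{1/2d}$ is Lipschitz, we have for every $x\in V_z$ that
\[
\big(\osc_{V_z}\omega_\ell(\cdot-u)\big)^2\leq C\ell^{-d-2}\big(\omega_\ell(x-u)+\ell^{-2d}\big).
\]
The function $\osc_zm$ vanishes unless $V_z$ meets $u+\La_\ell$ and contains a particle. Choosing $x$ to be an occupied site, we find $\sum_z(\osc_zm)^2\leq C\ell^{-d-2}G^2$, and hence $\sum_z(\osc_zG)^2\leq C\ell^{-d-2}$.

Let $f=(G-G(\eta_s))^2$, where $G(\eta_s)$ is constant under $\Q$. Then $\sum_z(\osc_zf)^2\leq C\ell^{-d-2}(f+\ell^{-d})$. By \eqref{flux},
\[
\frac d{dt}\big(\mu_t(f)+\ell^{-d}\big)^{1/2}\leq C\ell^{-d/2-1}\Big(\sum_{|z-u|\leq2\ell}J_z\Big)^{1/2}.
\]
We integrate and square. The same argument applies with $1-m$ in place of $m$.
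\end{proof}

\begin{lem}\label{lem_window}
Let $Z_{s,u}=[s,s+17\ell^2]\times(u+\La_{6\ell})$. If $m_\ell(s,u')$ is a function of $Y$ for all $u'\in u+\ell\Z^d$ with $|u'-u|\leq9\ell$, then
\[
\E\int_{Z_{s,u}}\cR_t\big(x,m_\ell(s,u)\big)\,d\sn\leq C\ell^2\Big(1+\E\int_s^{s+17\ell^2}\sum_{|z-u|\leq14\ell}J_z\Big).
\]
\end{lem}

\begin{proof}
Given $x$ and $A$, choose $u'$ as after \eqref{move}. We use \eqref{move} three times. It compares $\mu_t(\eta(x)\,|\,\eta|_A)$ with $m_\ell(s,u')$ and, for $A=\emptyset$, it compares $\rho_t(x)$ with $m_\ell(s,u')$ and with $m_\ell(s,u)$. By the triangle inequality,
\[
\cR_t(x,m_\ell(s,u))\leq C\ell^{-d}\sum_{|v|\leq8\ell}I_{x,x+v}+C\sum_{u'}\Q\big(h^2(m_\ell(t,u'),m_\ell(s,u'))\big).
\]
The claim follows from \eqref{path} and Lemma~\ref{lem_time}.
\end{proof}

\section{The skeleton equation with measurable coefficients}\label{sec_skel}

For a density $\rho$ and a current $j$, let
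\begin{equation}\label{eb}
\chi=\rho(1-\rho),\qquad e=\frac{|\nabla\rho|^2+|j|^2}\chi,\qquad b=\frac{\nabla\rho\cdot j}\chi.
\end{equation}

\begin{prop}\label{prop_skel}
For every $c_0\in(0,1]$ there exist $\alpha\in(0,1]$ and $C<\infty$, depending only on $c_0$ and $d$, with the following property. Let $\rho\colon\overline Q_r\to(0,1)$ be Lipschitz, let $j$ be bounded, and let $\partial_t\rho+\nabla\cdot j=0$. Then, for every $\theta\in(0,1]$,
\[
\int_{Q_{\theta r}}e\leq C\theta^{d+\alpha}\int_{Q_r}e+C\int_{Q_r}(c_0e+b)_+.
\]
\end{prop}

\begin{proof}
By scaling we take $r=1$. Write $p=\nabla\rho$. On the set where $p\neq0$ and $b\leq-\frac{c_0}2e$, let
\[
A=|p|^{-2}\big(-(p\cdot j)\,\mathrm{Id}-j\otimes p+p\otimes j\big),\qquad F=0.
\]
Elsewhere let $A=\mathrm{Id}$ and $F=(j+p)/\sqrt\chi$. Then $j=-A\nabla\rho+\sqrt\chi F$, we have $A\zeta\cdot\zeta\geq\frac{c_0}2|\zeta|^2$ and $|A|\leq C$, and $|F|^2\leq C\min(e,(c_0e+b)_+)$. Moreover
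\[
e\leq C\big(|\nabla\sqrt\rho|^2+|\nabla\sqrt{1-\rho}|^2+|F|^2\big).
\]
By symmetry it suffices to estimate $\nabla u$ for $u=\sqrt\rho$. We have $\partial_t\rho=\nabla\cdot(A\nabla\rho)-\nabla\cdot(ug)$ with $|g|\leq|F|$. Let $\cE=\int_{Q_1}e$ and $\cF=\int_{Q_1}|F|^2\leq C\cE$.

\textbf{The comparison.} Let $v$ solve $\partial_tv=\nabla\cdot(A\nabla v)$, with $v=\rho$ on the parabolic boundary. By the maximum principle, $v$ is bounded above and away from zero. The functions $w=\log(\rho/v)$ and $1-\rho/v$ lie in $L^2_tH^1_0$, and using them as test functions gives
\[
\frac d{dt}\int\Psi(\rho|v)=-\int\rho\,A\nabla w\cdot\nabla w+\int ug\cdot\nabla w\leq C\int|g|^2.
\]
Hence $\sup_t\int_{B_1}(u-\sqrt v)^2\leq C\cF$.

\textbf{The H\"older estimate.} Let $\phi\in C_c^1(B_1)$ satisfy $\int\phi^2=1$. The continuity equation gives $|\frac d{dt}\|\phi u\|_{L^2}|\leq C\|j/u\|_{L^2}$. With the Poincar\'e inequality, this yields a constant $a\geq0$ with $\int_{Q_1}(u-a)^2\leq C\cE$. The same bound then holds for $\sqrt v$, so that $\|v-a^2\|_{L^1(Q_1)}\leq C(\cE+a\sqrt\cE)$.

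The De Giorgi--Nash--Moser theorem \cite[Chapter~III]{LSU} states that a solution with bounded, uniformly elliptic, not necessarily symmetric coefficients has parabolic $C^\alpha(Q_{1/2})$ norm bounded by its $L^1(Q_1)$ norm. Therefore $\|v-a^2\|_{C^\alpha(Q_{1/2})}\leq C(\cE+a\sqrt\cE)$.

If $a$ exceeds a large multiple of $\sqrt\cE$, then $v\geq a^2/2$ on $Q_{1/2}$, and so $\osc_{Q_\theta}\sqrt v\leq C\theta^\alpha\sqrt\cE$. Otherwise $\osc_{Q_\theta}v\leq C\theta^\alpha\cE$. In both cases, for $\theta\leq\frac12$ and $u_0=\sqrt{v(0,0)}$,
\[
\sup_{|t|<\theta^2}\theta^{-d}\int_{B_\theta}(u-u_0)^2+\theta^{-d}\cF\leq\delta^2,\qquad\text{where }\delta^2=C\theta^\alpha\cE+C\theta^{-d}\cF.
\]

\textbf{The cutoff term.} Let $P(\theta)=\theta^{-d}\int_{Q_\theta}|\nabla u|^2$, and rescale $Q_\theta$ to $Q_1$. Let $\sqrt\gamma=u_0+\delta$ and $U=u-\sqrt\gamma$, so that $\sup_t\|U\|_{L^2(B_1)}\leq C\delta$ and $\delta\leq\sqrt\gamma$. Testing the equation with $\zeta^2\log(\rho/\gamma)$, for a cutoff $\zeta$ of $Q_{1/2}$ in $Q_1$, gives
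\[
P(\theta/2)\leq C\delta^2+C\int_{Q_1}\Big(\Psi(\rho|\gamma)+\rho\log^2\frac\rho\gamma\Big)\leq C\delta^2+C\int_{Q_1}\Big(U^2+\gamma^{-1/d}|U|^{2+2/d}\Big).
\]
The Gagliardo--Nirenberg--Sobolev inequality gives $\int_{B_1}|U|^{2+2/d}\leq C\|U\|_{H^1}\|U\|_{L^2}^{1+2/d}$. Therefore
\[
P(\theta/2)\leq C\delta^2+C\delta P(\theta)^{1/2}\leq\tfrac14P(\theta)+C\theta^\alpha\cE+C\theta^{-d}\cF.
\]
Iterating over dyadic $\theta$ yields $P(\theta)\leq C\theta^\alpha\cE+C\theta^{-d}\cF$, which completes the proof.
\end{proof}

\section{Decay of the dissipation}\label{sec_decay}

\subsection{The coarse-grained fields}
Fix an integer $N\geq1$, and let $r\leq\sqrt{t_*}$ be large depending on $N$. Define
\[
\sigma=\frac1{20(N+2)(d+2)},\qquad\ell_n=\lfloor r^{1-(N+2-n)\sigma}\rfloor\quad(0\leq n\leq N),\qquad\ve=r^{-d}.
\]
In particular $(r/\ell_0)^{d+2}\leq Cr^{1/20}$. Let $Y_r$ be the collection of all $m_{\ell_n}(s,u)$ with $0\leq n\leq N$ and $(s,u)\in Q_r\cap(\ell_n^2\Z\times\ell_n\Z^d)$. The weights in \eqref{block} are proportional to integers of polynomial size, so $Y_r$ takes at most $\exp(C_Nr^{1/20}\log r)$ values. In this section $Y$ is admissible at scale $r$ and determines $Y_r$. We write $\sA=\cD(r)+K$.

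We identify a function $f$ on $\R\times\Z^d$ with the measure $f\sn$. Let $\mathrm U_{z,x}$ be the uniform probability on the segment from $z$ to $x$, and define
\[
\bj=\sum_z\sum_{x\in V_z}\dot\rho_z(x)\,(x-z)\,\mathrm U_{z,x}\,dt.
\]
Let $|\bj|$ be the same sum with absolute values. Then $\partial_t\rho+\nabla\cdot\bj=0$ in $Q_{r-2R}$.

Let $\varphi$ be the probability density proportional to $(1-s^2/\ell_0^4)_+^{2d}\,\psi(y/\ell_0)$. Let $\kappa_0$ be its spatial convolution with the indicator of $[-\frac12,\frac12]^d$. Let $\Theta_L=|Q_L|^{-1}\mathbf 1_{Q_L}$ and $\kappa_n=\Theta_{\ell_n}*\kappa_{n-1}$. Then $\kappa_n*\sn=1$, $\kappa_n\leq C\ell_n^{-d-2}$, and $\kappa_n$ is supported in $Q_{2\ell_n}$. We define
\[
\rho_n=\ve+(1-2\ve)\,\kappa_n*\rho,\qquad j_n=(1-2\ve)\,\kappa_n*\bj,\qquad\lambda_n=\log\frac{\rho_n}{1-\rho_n},
\]
and we define $\chi_n$, $e_n$, and $b_n=\nabla\lambda_n\cdot j_n$ by \eqref{eb}. These fields satisfy the continuity equation. Finally, let $\iota(t,z)=J_z^{V_z}+k_z$ for $V_z\subset\La_r$. Its mass in $Q_r$ is at most $C\sA$.

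\begin{lem}\label{lem_fisher}
If $K\leq2r^{1/10}$, then on $Q_{3r/4}$,
\[
\chi_n^{-1}\big(|\nabla\rho_n|^2+(\kappa_n*|\bj|)^2\big)\leq C\kappa_n*\iota+g_n,
\]
where $g_n\geq0$ and $\int_{Q_{3r/4}}g_n\leq C\ve\sA$. The constants do not depend on $N$.
\end{lem}

\begin{proof}
The function $(\rho,p)\mapsto|p|^2/(\rho(1-\rho))$ is convex, so it suffices to treat $n=0$ on a slightly larger cylinder. Let $\bar\chi_z=\min(\sum_{V_z}\rho,\sum_{V_z}(1-\rho))$. By \eqref{flux} with $\La=V_z$, and because $h^2(\rho(z),\rho(z+e_i))\leq J_z^{V_z}$,
\[
|\dot\rho_z(x)|+|\rho(z+e_i)-\rho(z)|\leq C(\iota\,\bar\chi_z)^{1/2}+Ck_z.
\]
Let $\varphi^*(s,y)=\sup_{|y'-y|\leq R+1}\varphi(s,y')$. Then
\[
|\nabla\rho_0|+\kappa_0*|\bj|\leq C(\varphi^**\iota)^{1/2}(\varphi^**\bar\chi)^{1/2}+C\varphi^**k.
\]
Since $\psi^{1/2d}$ is Lipschitz and $\ell_0^{-2d}\leq\ve$, we have for $|y'-y|\leq R$ that
\[
\varphi^*(s,y')\leq C\big(\kappa_0+\ve\,\Theta_{2\ell_0}\big)(s,y).
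\]
It follows that $\varphi^**\bar\chi\leq C\chi_0$. By \eqref{cost}, we also have $\varphi^**k\leq CK\ell_0^{-d-2}\leq C\ve\leq C\chi_0$. The left side of the claim is therefore at most $C\varphi^**\iota\leq C\kappa_0*\iota+C\ve\,\Theta_{2\ell_0}*\iota$.
\end{proof}

\begin{lem}\label{lem_R}
Let $\sR_n=\int\kappa_n(X')\int_{Q_{3r/4}}\cR_t\big(x,\rho_n((t,x)+X')\big)\,d\sn\,dX'$. Then
\[
\E\sR_n\leq C\ell_n^2\big(\E\cD(r)+r^{1/20}\big).
\]
\end{lem}

\begin{proof}
Write $\ell=\ell_n$. Given $(t,x)$, choose a grid point $(s,u)$ with $t-s\in[8\ell^2,9\ell^2)$ and $|x-u|\leq\ell$. Up to an error $\ve$, the number $\rho_n((t,x)+X')$ is an average of $\rho$ over $Z_{s,u}$ with weights at most $C\ell^{-d-2}$. Moreover $h^2(\rho_t(x),\gamma)\leq\cR_t(x,\gamma)$. By convexity and the triangle inequality,
\[
\sR_n\leq C\sum_{s,u}\int_{Z_{s,u}}\cR_t(x,m_\ell(s,u))\,d\sn+C\ve r^{d+2}.
\]
There are at most $Cr^{1/20}$ windows and they have bounded overlap, so Lemma~\ref{lem_window} gives the claim.
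\end{proof}

\subsection{The coarse-grained entropy inequality}
Let $\sM=\sA+\sum_n\ell_n^{-2}\sR_n+r^{1/20}$.

\begin{prop}\label{prop_coarse}
There is $c_0\in(0,1]$, independent of $N$, with the following property. Let $K\leq2r^{1/10}$, $0\leq n\leq N$, and $r^\sigma\ell_n/2\leq L\leq r/4$. Then there is a function $E\geq0$ with
\[
\int_{Q_{r/4}}E\leq Cr^{-\sigma}(\log r)^2\,\sM+CK
\]
such that
\begin{align}
\Theta_L*(c_0e_n+b_n)&\leq E\quad\text{on }Q_{r/4},\label{cone}\\
c_0|Q_L|^{-1}\cD(L/2)+\Theta_L*b_n&\leq E\quad\text{on }Q_{L/4}.\label{back}
\end{align}
\end{prop}

\begin{proof}
Let $X\in Q_{r/4}$ and $X'\in Q_{2\ell_n}$, and write $X-X'+Q_L=(t_1,t_2)\times B$. We apply Proposition~\ref{prop_entropy} with $\La=B\cap\Z^d$, $\La'=\La_r$, and the shifted profile $\gamma=\rho_n(\cdot+X')$. We discard the entropy at time $t_2$, integrate against $\kappa_n(X')\,dX'$, and divide by $|Q_L|$. Because the cylinder and the profile are shifted together, no commutator appears. Indeed, for a measure $\mathsf m$ and a function $\phi$,
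\begin{equation}\label{shift}
\frac1{|Q_L|}\int\kappa_n(X')\int_{X-X'+Q_L}\phi(\cdot+X')\,d\mathsf m\,dX'=\Theta_L*\big(\phi\,(\kappa_n*\mathsf m)\big)(X).
\end{equation}
The function $E$ is a constant multiple of the sum of the errors below. We estimate their integrals over $X$.

\textbf{The entropy and cutoff terms.} After normalization and integration over $X$, a sum over $\La$ at time $t_1$ carries the weight $CL^{-2}$. A time integral of a sum over $\partial\La$ carries the weight $CL^{-1}$, and one over $\La$ carries the weight $C$. By \eqref{cost} and \eqref{chain}, the initial entropy and the right side in Proposition~\ref{prop_entropy} contribute at most
\[
C(\log r)^2\big(L^{-2}\sR_n+L^{-1}(\sA\sR_n)^{1/2}+L^{-1}\sA\big)+CK\leq Cr^{-\sigma}(\log r)^2\sM+CK.
\]

\textbf{The current term.} The sum involving $\lambda\dot\rho_z$ equals $\int_B\nabla\lambda\cdot d\bj$, up to the integral of $|\nabla\lambda|\,d|\bj|$ over a layer of width $2R$ about $B$. By \eqref{shift}, the main part gives $(1-2\ve)^{-1}\Theta_L*b_n$. By Lemma~\ref{lem_fisher}, the layer contributes at most $CL^{-1}\int_{Q_{3r/4}}|\nabla\lambda_n|\,(\kappa_n*|\bj|)\leq CL^{-1}\sA$.

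\textbf{The time derivative term.} By \eqref{shift} and $\kappa_n*\sn=1$, this term is the convolution of $\Theta_L$ with
\[
\partial_t\lambda_n\,(\kappa_n*\rho-\rho_n)=-\frac\ve{1-2\ve}\,\partial_t\log\chi_n.
\]
It is therefore at most $C\ve L^{-2}\log r$ in absolute value. Its integral is at most $C(r/L)^2\log r\leq Cr^{1/20-\sigma}\log r$.

\textbf{The dissipation term.} We have $\sum_{z\in\La}\iota\leq CD_\La+\sum_{V_z\subset\La}k_z+\sum_{\partial\La}a_z$. Up to errors already counted, the dissipation is thus at least $c\,\Theta_L*\kappa_n*\iota$. Lemma~\ref{lem_fisher} now gives \eqref{cone}, with the further error $C\Theta_L*g_n$. If $X\in Q_{L/4}$, then $X-X'+Q_L\supset Q_{L/2}$, and the monotonicity of $D_\La$ gives \eqref{back}.
\end{proof}

\subsection{The iteration}
From now on $\alpha$ is the exponent that Proposition~\ref{prop_skel} assigns to this $c_0$.

\begin{thm}\label{thm_decay}
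For every initial law, every center $(t_*,x_*)$, and $1\leq r\leq\sqrt{t_*}/2$,
\[
\cD^*(r)\leq Cr^d\big(r/\sqrt{t_*}\big)^{\alpha/2}+Cr^{1/10}.
\]
\end{thm}

\begin{proof}
Let $\vartheta\in(0,\frac1{16}]$. We first fix an outcome of $Y$ with $K\leq2r^{1/10}$.

\textbf{The choice of scale.} Let $G_n=\Theta_{\ell_{n+1}}*e_n-e_{n+1}$. The quantities $e$ and $e\pm2b=|\nabla\rho\pm j|^2/\chi$ are convex functions of $(\rho,\nabla\rho,j)$. By Jensen's inequality,
\[
G_n\geq0\quad\text{and}\quad b_{n+1}\leq\Theta_{\ell_{n+1}}*b_n+\tfrac12G_n.
\]
Let $\varrho_0=r/2$ and $\varrho_{n+1}=\varrho_n-\ell_{n+1}\geq r/4$. Then $\int_{Q_{r/4}}G_n\leq\int_{Q_{\varrho_n}}e_n-\int_{Q_{\varrho_{n+1}}}e_{n+1}$. The right side telescopes, so by Lemma~\ref{lem_fisher} there is $n<N$ with $\int_{Q_{r/4}}G_n\leq C\sA/N$. For this $n$, inequality \eqref{cone} with $L=\ell_{n+1}$ gives
\[
\int_{Q_{r/4}}(c_0e_{n+1}+b_{n+1})_+\leq C\sA/N+Cr^{-\sigma}(\log r)^2\sM+CK.
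\]

\textbf{The decay over one step.} We use \eqref{back} at level $n+1$ with $L=2\vartheta r$, which is allowed for large $r$, and average over $Q_{L/4}$. Since $|b|\leq e$, this gives
\[
c_0\cD(\vartheta r)\leq\int_{Q_{4\vartheta r}}e_{n+1}+C\int_{Q_{r/4}}E.
\]
Proposition~\ref{prop_skel} on $Q_{r/4}$ and Lemma~\ref{lem_fisher} then yield
\[
\cD(\vartheta r)\leq C_1\big(\vartheta^{d+\alpha}+N^{-1}\big)\sA+Cr^{-\sigma}(\log r)^2\sM+CK,
\]
with $C_1$ independent of $\vartheta$ and $N$.

The outcomes with $K>2r^{1/10}$ have total probability at most $\exp(-r^{1/10})$, and always $\cD(\vartheta r)\leq Cr^{d+2}$. By Lemma~\ref{lem_R}, $\E\sM\leq C_N(\E\cD(r)+r^{1/10})$. We choose first $\vartheta$ small, then $N$ large, and then $r_0$ large. For $r\geq r_0$ we obtain
\begin{equation}\label{step}
\E\cD(\vartheta r)\leq\vartheta^{d+\alpha/2}\,\E\cD(r)+Cr^{1/10}.
\end{equation}

\textbf{Conclusion.} Let $Y'$ be admissible at scale $\vartheta r$. After increasing $r_0$, the pair $Y=(Y',Y_r)$ is admissible at scale $r$. Refinement increases $\E\cD(\vartheta r)$, so \eqref{step} implies that
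\[
\cD^*(\vartheta r)\leq\vartheta^{d+\alpha/2}\cD^*(r)+Cr^{1/10}\qquad\text{for }r_0\leq r\leq\sqrt{t_*}.
\]
We iterate from the scale $\sqrt{t_*}/2$, where Proposition~\ref{prop_apriori} applies, and use that $\cD^*$ is nondecreasing. For $r\leq r_0$ the claim is trivial.
\end{proof}

\section{Local equilibrium}\label{sec_le}

In this section, an observation consisting of boundedly many block densities at scales at most $r$ takes at most $r^C$ values. It is therefore admissible at scale $r$ once $r$ is large. All estimates are trivial for bounded $r$.

\subsection{Comparison of blocks}

\begin{prop}\label{prop_blocks}
If $\ell/2\leq\ell'\leq\ell\leq\sqrt t/200$, $|u-u'|\leq\ell$, and $|t-t'|\leq\ell^2$, then
\[
\E\big|m_\ell(t,u)-m_{\ell'}(t',u')\big|\leq C\big(\ell/\sqrt t\big)^{\alpha/4}+C\ell^{-9/20}.
\]
\end{prop}

\begin{proof}
We center at $(t,u)$ and let $r=100\ell$, $s=-2\ell^2$, and $Y=(m_\ell(s,0),m_{\ell'}(s,u'))$. Let $\Delta=\ell^{-d}(1+\cD^*(r))$. By Lemma~\ref{lem_time}, at every time in $[s,\ell^2]$ each of the two blocks is at mean square $h$-distance at most $C\Delta$ from its value at time $s$.

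We now apply \eqref{move} with $A=\emptyset$ to each block, average over $(\tau,x)\in[s,0]\times\La_\ell$, and use \eqref{path}. This shows that both components of $Y$ are at mean square $h$-distance at most $C\Delta$ from $\rho_\tau(x)$, and hence from each other. The claim follows from Theorem~\ref{thm_decay}.
\end{proof}

\subsection{The estimate at a fixed time}
Let $\delta=\alpha/(4d+2\alpha)$. For $r\leq t_*^\delta$ and $t_*$ large, Theorem~\ref{thm_decay} gives $\cD^*(r)\leq Cr^{1/10}$.

\begin{prop}\label{prop_fixed}
Let $1\leq r\leq t^\delta$, $x\in\Z^d$, and $\ell_*=\lfloor r^{1/5}\rfloor$. There is $\tau\in[0,\sqrt r]$ such that, for every $n\geq1$,
\[
\big\|\bar\mu_t-\E\,\nu_{m_{\ell_*}(t+\tau,x)}\big\|_{x+\La_n}\leq Cn^{2d}r^{-1/10}.
\]
\end{prop}

\begin{proof}
We center at $(t,x)$ and may assume that $n\leq\ell_*$. Let $\ell=\lfloor r/100\rfloor$ and $\La=\La_\ell$. Let $s_0=c_1\ell$, with $c_1$ small and fixed below.

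\textbf{The entropy at time $-s_0$.} Let $Y$ consist of the blocks required in Lemma~\ref{lem_window} for $(s,u)=(-3\ell^2,0)$. Let $\ve=r^{-d}$ and $\gamma=\ve+(1-2\ve)m_\ell(s,0)$. We apply Proposition~\ref{prop_entropy} with this constant profile, for which the terms containing $\lambda$ vanish. We take $t_2=-s_0$, and we average over $t_1\in[-3\ell^2,-2\ell^2]$ and over the boxes $\La_i$ with $\ell\leq i\leq2\ell$. By \eqref{cost}, \eqref{chain}, and Lemma~\ref{lem_window}, the entropy $H=H_\La(\mu_{-s_0}|\nu_\gamma)$ satisfies
\[
\E H\leq C(\log r)^2\big(1+\cD^*(r)+\E K\big)\leq Cr^{1/10}(\log r)^2.
\]

\textbf{Analyticity.} Let $\cL_z$ be the $z$-th term of \eqref{gen}, let $\cL^\La=\sum_{V_z\subset\La}\cL_z$, and let $S_w=e^{w\cL^\La}$. By local balance, $c_z$ is a sum of constant flows along cycles of bounded length. On a cycle $(\xi_i)$ we have
\[
\sum_if(\xi_i)\big(g(\xi_{i+1})-g(\xi_i)\big)=\sum_i\big(f(\xi_i)-f(\xi_1)\big)\big(g(\xi_{i+1})-g(\xi_i)\big).
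\]
Summing over cycles gives the sector condition $\langle f,\cL^\La g\rangle^2\leq C\langle f,\cL^\La f\rangle\langle g,\cL^\La g\rangle$ in $L^2(\nu_\gamma)$, uniformly in $\La$ and $\gamma$. Hence $S_w$ is a contraction of complex $L^2(\nu_\gamma)$ for $|\arg w|\leq\theta_0$, where $\theta_0>0$ is fixed. It is a contraction of $L^\infty$ for $w>0$.

We apply Stein's interpolation theorem \cite[Chapter~III]{Ste} to $\zeta\mapsto S_{se^{i\theta\zeta}}$ on the strip $0\leq\operatorname{Re}\zeta\leq1$, for $|\theta|\leq\theta_0$. It shows that $S_w$ is a contraction of $L^p(\nu_\gamma)$ for $p\geq2$ and $|\arg w|\leq2\theta_0/p$. By Cauchy's formula, $\|\cL^\La S_s\|_{L^p\to L^p}\leq Cp/s$.

\textbf{Regularity in time.} Let $|f|\leq1$ depend only on $\La_n$, let $0\leq\tau\leq\sqrt r$, and let $G=(S_{s_0+\tau}-S_{s_0})f$. Couple the dynamics of $\cL$ and $\cL^\La$ through their clocks. A discrepancy reaches $\La_n$ within time $2s_0$ only along a chain of $i\geq c\ell$ successive rings. This has probability at most $C\ell^d(Cs_0)^i/i!\leq Ce^{-cr}$ if $c_1$ is small. Since $\bar\mu_{-s_0}=\E\mu_{-s_0}$, it follows that
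\[
|\bar\mu_\tau(f)-\bar\mu_0(f)|\leq\E\mu_{-s_0}(|G|)+Ce^{-cr}.
\]
For $p=r^{1/4}$ we have $\|G\|_{L^p(\nu_\gamma)}\leq Cp\tau/s_0\leq Cr^{-1/4}$. The event $\{|G|>e\|G\|_{L^p}\}$ has $\nu_\gamma$-probability at most $e^{-p}$. By the entropy inequality, its $\mu_{-s_0}$-probability is at most $(H+1)/p$. Since $|G|\leq2$, we conclude that
\begin{equation}\label{timereg}
\|\bar\mu_\tau-\bar\mu_0\|_{\La_n}\leq Cr^{-1/4}(1+\E H)\leq Cr^{-1/10}.
\end{equation}

\textbf{Conclusion.} Using the trivial observation in the bound for $\cD^*(r)$, we find $\tau\in[0,\sqrt r]$ with $D_{\La_r}(\bar\mu_\tau)\leq Cr^{-2/5}$. Let $(y_x)_{x\in\La_n}$ be independent of each other and of the process, with law $\omega_{\ell_*}$. The law of $(\eta_\tau(y_x))_{x\in\La_n}$ is the marginal of $\E\,\nu_{m_{\ell_*}(\tau,0)}$.

The $y_x$ are distinct except with probability $Cn^{2d}\ell_*^{-d}$. When they are, $x\mapsto y_x$ extends to a product of at most $|\La_n|$ transpositions of $\La_{\ell_*}$. By \eqref{path}, each transposition moves the marginal of $\bar\mu_\tau$ on $\La_r$ by at most $C(\ell_*r^{-2/5})^{1/2}\leq Cr^{-1/10}$ in Hellinger distance, and hence in total variation. Together with \eqref{timereg}, this completes the proof.
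\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We may assume that $\ell\leq\sqrt t/200$. Apply Proposition~\ref{prop_fixed} with $r=\min(\ell,t^\delta)$. We use Proposition~\ref{prop_blocks} at the point $(t+\tau,x)$ to pass from $\ell_*$ to $\ell$ by doubling. We use it twice more at scale $\ell$, to pass to $(t,x)$ and then to $(s,y)$. Summing the geometric series,
\[
\E\big|m_{\ell_*}(t+\tau,x)-m_\ell(s,y)\big|\leq C\big(\ell/\sqrt t\big)^{\alpha/4}+Cr^{-9/100}.
\]
The claim follows because $\|\nu_a-\nu_b\|_{\La_n}\leq Cn^d|a-b|$ and $r^{-1}\leq\ell^{-1}+(\ell/\sqrt t)^{2\delta}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_main}]
For the first claim take $\ell=\lfloor t^{1/4}\rfloor$, and note that the mixtures of Bernoulli measures form a weakly closed set. For the H\"older estimate let $\Delta=1+|x-y|+|t-s|^{1/2}$ and $\ell=\lceil\max(\Delta,t^{1/4})\rceil$. The estimate is trivial unless $\ell\leq\sqrt t$. In that case we apply Theorem~\ref{thm_main} at $(t,x)$ and at $(s,y)$, with the same block $m_\ell(t,x)$.
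\end{proof}

\subsection{Convergence to equilibrium}\label{sec_conv}

\begin{proof}[Proof of Theorem~\ref{thm_conv}]
Here the process starts at time $0$, the observation is trivial, and constants may depend on $\gamma$. Write $H_n=H_{\La_n}(\bar\mu_t|\nu_\gamma)$ and $D_n=D_{\La_n}(\bar\mu_t)$, with $D_n=0$ for $n\leq0$. For large $L$ let
\[
\cH(t)=L^{-d-1}\sum_{n\geq1}e^{-n/L}H_n,\qquad\cG(t)=L^{-d-1}\sum_{n\geq1}e^{-n/L}D_n.
\]
We will show that $\cH(L^2)\to0$ as $L\to\infty$.

\textbf{Propagation of entropy.} We apply Proposition~\ref{prop_entropy} with $\La=\La_n$ and $\La'=\La_{n+2R}$. The sets $V_z\setminus\La_n$ split into boundedly many disjoint families, and relative entropy with respect to a product measure is superadditive. Hence $\sum_{\partial\La}\delta_z^2\leq C(H_{n+2R}-H_n)$. By the monotonicity of $I_b^\La$, we also have $\sum_{\partial\La}a_z\leq C(D_{n+2R}-D_{n-2R})$. Summation by parts gives
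\[
\cH\Big|_{t_1}^{t_2}+c\int_{t_1}^{t_2}\cG\leq\frac CL\int_{t_1}^{t_2}\big((\cG\cH)^{1/2}+\cG\big)\leq\frac c2\int_{t_1}^{t_2}\cG+\frac C{L^2}\int_{t_1}^{t_2}\cH.
\]
Since $\cH\leq C$, it follows that $\int_0^{L^2}\cG\leq C$. By Gr\"onwall's inequality, $\cH(L^2)\leq C\cH(t_1)$ for every $t_1\in[0,L^2]$.

\textbf{The initial layer.} Fix $\theta\in(0,1)$ and an integer $M\geq\theta^{-2}$. For $\ell=\lfloor2^{-i}L\rfloor$ and $1\leq i\leq M$, the intervals $[\theta\ell^2/2,\theta\ell^2]$ are disjoint. Therefore, for one of these $\ell$, there is $t_1\leq\theta\ell^2$ with $\ell^2\cG(t_1)\leq C/(M\theta)\leq C\theta$. By \eqref{chain}, \eqref{move}, \eqref{path}, and Lemma~\ref{lem_time} with $s=0$,
\[
\cH(t_1)\leq C\ell^2\cG(t_1)+C\theta\int_0^{L^2}\cG+C\ell^{-d}+C\frac{\ell^d}{L^d}\sum_{u\in\ell\Z^d}e^{-|u|/L}h^2\big(m_\ell(0,u),\gamma\big).
\]
For each of the finitely many $i$, the last term vanishes as $L\to\infty$, by the hypothesis on $\eta$ and dominated convergence. Hence $\limsup_L\cH(L^2)\leq C\theta$, and $\theta$ is arbitrary.

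\textbf{Conclusion.} We have shown that $H_{\La_L}(\bar\mu_{L^2}|\nu_\gamma)=o(L^d)$. Fix $\ve\in(0,1)$. By Hoeffding's inequality and the entropy inequality, $m_{\lfloor\ve L\rfloor}(L^2,0)\to\gamma$ in probability. Theorem~\ref{thm_main} with $t=L^2$ and $\ell=\lfloor\ve L\rfloor$ then gives $\limsup_t\|\bar\mu_t-\nu_\gamma\|_{\La_n}\leq Cn^{2d}\ve^\beta$. Letting $\ve\to0$ completes the proof.
\end{proof}

\end{document}
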